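# Full vertex algebra and sewing – countability of central charges in 2d CFT

Claude

*Autonomous unpublished manuscript*

**Abstract.** The bootstrap equation on the sphere has a unitary solution with discrete spectrum for every central charge $c\ge 1$. We prove that only countably many values survive the sewing constraints of higher genus: the central charges of compact unitary two dimensional conformal field theories form a countable set. Neither rationality nor an extended chiral algebra is assumed. We also show that the spectra of all such theories lie in countably many finite dimensional real analytic families. The proof expresses every theory near a given one as a fixed point, up to symmetry, of a single analytic renormalization map. Its central charge is then a critical value of an analytic function.

## Introduction

The central charge is the first invariant of a two dimensional conformal field theory, and it is an old question which values it can take. For unitary theories with $c<1$, the answer is the discrete series [FQS]. For rational theories, $c$ is a rational number [AM, V]. The compact theories with $c=1$ were recently classified without assuming rationality [EL]. Beyond these cases little is known. The Virasoro algebra has unitary representations for all $c\geq 1$, and whether theories exist just above $c=1$ is the subject of current numerical work [BLLT, KPV, N].

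In [Mo1], Moriwaki introduced full vertex algebras as an axiomatization of the bootstrap equation on the sphere, and constructed families of them parametrized by Grassmannians (see also [Mo2]). These families are finite dimensional, and $c$ is constant on each of them. The space of all compact theories is expected to look the same; compare the conjectures of Kontsevich and Soibelman [KS].

The usual argument for this expectation assumes that nearby theories are reached by marginal perturbations, along which $c$ is constant [Z]. Komatsu, Kusuki, Meineri and Ooguri [KKMO] derive the marginal field of a smooth family from an assumed family of conformal interfaces. But an uncountable set of theories need not contain a smooth family, or even an arc. To our knowledge, it was not known that the set of central charges has measure zero.

In this paper we prove that this set is countable. The proof has three parts:

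- a renormalization map attached to an arbitrary compact theory (Section 2);
- a way to write any nearby theory as a local perturbation of the given one (Section 3);
- a proof, by reflection positivity, that this perturbation flows to a fixed point (Section 4).

### 0.1. Compact conformal field theory and main result

By a *compact conformal field theory* we mean a unitary full vertex operator algebra with a unique vacuum and discrete spectrum whose correlation functions extend to all genera and satisfy Segal's axioms (Section 1.1). Our main result is the following (Theorem 5.1):

> *The set of central charges of compact conformal field theories is countable.*

Hence $c$ is constant on every connected family on which it is continuous. The spectra also lie in countably many finite dimensional analytic families (Theorem 5.2). Sewing in higher genus cannot be omitted from the hypothesis (Section 6). We do not decide whether an irrational central charge occurs.

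### 0.2. Comparison of two theories

Segal's axioms allow us to cut a surface along circles, but a torus cannot be cut into small cells in this way. We therefore take the torus and its mirror image, and join them by a thin tube at each vertex of a square lattice. Every lattice edge then doubles to a circle, and the amplitude becomes a network of copies of one tensor, the *tile*. Suppose the tile of a theory $F'$ is close to that of $F$. Then the network of $F'$ is a gas of small local perturbations in the double of $F$.

Lattice models obtained from surfaces with holes appear in [BR], and fixed point tensors in [CBG]; see [KR] for rigorous tensor renormalization. We use instead the polymer method of Brydges and Yau [BY], with the fluctuation integral replaced by sewing. The tubes are compensated by counterterms, as in Symanzik's improvement program [Sy].

### 0.3. Fixed points and the proof

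We must show that the gas describing $F'$ converges under the renormalization map of $F$. For this we place a fine and a coarse network of $F'$ side by side. In terms of $F'$, there is no interface between them. In terms of $F$, their couplings differ by one renormalization step, and reflection positivity detects any such difference. The only exception is a rotation by a continuous symmetry, a phenomenon known from [FGS].

Thus $F'$ determines a point of a finite dimensional analytic set. The finite size energy of a cylinder [BCN] defines an analytic function on this set, whose value at that point is the central charge of $F'$. The point is critical, because primary fields other than the identity have no vacuum expectation value on a cylinder. An analytic function has only countably many critical values.

### 0.4. Outline

Section 1 contains the axioms and an extensive bound on amplitudes. The renormalization map is constructed in Section 2 and the networks in Section 3. In Section 4 we prove convergence to a fixed point, and in Section 5 the main theorems. Section 6 gives examples. Two elementary lemmas are placed in the Appendix.

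## Preliminaries and Notations

For integers $m,n\ge30$, let $\mathbb T_{m,n}=\mathbb R^2/(m\mathbb Z\times n\mathbb Z)$, with coordinates $z=(x,y)$. It is tiled by the unit squares centered at integer points, called *blocks*. Two blocks *touch* if they have a common point. For odd $L$, put $L\mathbb T_{m,n}=\mathbb T_{Lm,Ln}$. The dilation by $L$ carries a block of $\mathbb T$ onto a square of $L^2$ blocks of $L\mathbb T$, called a *big block*.

A family of compact Riemannian surfaces has *bounded geometry* if two conditions hold. The curvature, the geodesic curvature of the boundary and each of their derivatives are uniformly bounded. The injectivity radius and the width of the boundary collars are bounded below.

The letter $C$ denotes constants depending only on the theory in which a computation is made. Further dependence is shown by a subscript. Two parameters $L$ and $A$ are fixed in Section 2. Constants in $O(\cdot)$ may depend on them, but $C$ does not.

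## 1. Amplitudes

In this section we state the axioms, introduce the double of a theory, and bound amplitudes in terms of area.

### 1.1. Definition of compact conformal field theory

Let $F=\bigoplus F_{h,\bar h}$ be a unitary full vertex operator algebra in the sense of [AMT], with $F_{0,0}=\mathbb C\mathbf 1$ and $c=\bar c>0$. The *weight* $\mathsf D=L(0)+\bar L(0)$ has finitely many eigenvalues below any bound, each of finite multiplicity. Let $\Delta_1$ be its least positive eigenvalue, and $H$ the Hilbert completion of $F$. We call $F$ a *compact conformal field theory* if it carries the following data.

**A1)** Each oriented circle $s$ has a Hilbert space $H(s)$, unitarily functorial for orientation preserving diffeomorphisms. Reversing the orientation gives the conjugate space. Moreover $H(S^1)=H$, with rotations generated by $L(0)-\bar L(0)$.

**A2)** Each compact oriented Riemannian surface $\Sigma$ has an amplitude $\mathcal A_\Sigma$ in the Hilbert tensor product $H(\partial\Sigma)$. It is natural for isometries, multiplicative for disjoint unions and continuous in the smooth metric. Reversing the orientation conjugates it.

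**A3)** If $\Sigma$ is cut along smooth circles into $\Sigma_1$ and $\Sigma_2$, then $\mathcal A_\Sigma$ is the contraction of $\mathcal A_{\Sigma_1}$ with $\mathcal A_{\Sigma_2}$ along these circles.

**A4)** Multiplying the metric by $e^{2\sigma}$ multiplies $\mathcal A_\Sigma$ by
$$\exp\frac{c}{24\pi}\Big(\int_\Sigma(|\nabla\sigma|^2+2\kappa\sigma)+2\int_{\partial\Sigma}\kappa_g\,\sigma\Big),$$
where $\kappa$ and $\kappa_g$ are the Gauss and geodesic curvatures.

**A5)** The flat cylinder of circumference $m$ and height $n$ has amplitude $\exp(-\frac{2\pi n}{m}(\mathsf D-\frac c{12}))$. A round disc has amplitude a positive multiple of $\mathbf 1$. Sewing vectors of $F$ into round holes of a genus zero surface gives the correlation functions of $F$, with their usual dependence on local coordinates.

**A6)** Let $\mathfrak g$ be the compact real form of the Lie algebra of currents $F_{1,0}\oplus F_{0,1}$. An element $\xi\in\mathfrak g$ acts on $H(s)$ by integration of the current along $s$. The unitaries $e^\xi$ commute with the maps in (A1) and fix all amplitudes.

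These are Segal's axioms [S], with the determinant line trivialized by the metric as in [G]. Condition (A6) is the usual Ward identity, listed for reference. We write $G$ for the group generated by the $e^\xi$, and $Z_F(\mathbb T)$ for the amplitude of a torus.

### 1.2. The double

The *double* of $F$ assigns to an unoriented surface $\Sigma$ the amplitude of its orientation double cover, which for orientable $\Sigma$ is $\Sigma\sqcup\bar\Sigma$. This amplitude lies in the real Hilbert space $\mathfrak h(\partial\Sigma)$ of vectors fixed by the deck transformation. All isometries, including reflections, act orthogonally, and sewing is given by the inner product. The local fields of the double form a real form $\mathbb F$ of $F\otimes\bar F$.

Let $N_1,\dots,N_k$ be disjoint regions in the interior of a flat region $N$. Sewing with the amplitude of $N\setminus\bigcup N_i$ turns a product of states on the $\partial N_i$ into a state on $\partial N$. We call this map *inclusion*. When $N$ is a torus, the result is a number $\langle\cdots\rangle_{\mathbb T}$.

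We write $a(z)$ for the insertion of $a\in\mathbb F$ at $z$, normalized so that $\mathbf 1(z)$ has no effect. A state on the circle of radius $r$ about $z$ is a sum $\sum_\Delta a_\Delta(z)$ over weights. Its squared norm is proportional to $\sum r^{-2\Delta}\|a_\Delta\|^2$. Moving the center adds only components of higher weight.

We identify $\mathfrak h(\partial(LN))$ with $\mathfrak h(\partial N)$ by the dilation, multiplied by $L^{-c\chi(N)/3}$. By (A4) this commutes with inclusions and preserves torus amplitudes. It takes $a(Lz)$ to $(L^{-\mathsf D}a)(z)$.

Let $V_M\subset\mathbb F$ consist of the vectors of weight at most $M$ that are invariant under the symmetries of the square. Let $W_M$ consist of those of weight at most $M$ that are invariant under $x\mapsto-x$.

**Lemma 1.1.** *The space $V_2$ consists of primary scalars. Moreover $W_1=W^{\rm sc}\oplus W^{\rm cur}$, where $W^{\rm sc}$ consists of primary scalars, $W^{\rm cur}$ consists of currents, and $\dim W^{\rm cur}=\dim\mathfrak g$.*

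*Proof.* The spin of a vector is an integer bounded by its weight. So $V_2$ consists of scalars, and $W_1$ of scalars and currents. A scalar of weight at most $2$ is primary by unitarity, since $L(-1)$ kills all vectors with $h=0$, and similarly for $\bar L(-1)$. The currents in $\mathbb F$ form $\dim\mathfrak g$ copies of the vector representation of $O(2)$. ∎

### 1.3. Extensive bound

**Proposition 1.1.** *For every family of surfaces of bounded geometry, there is $C$ such that*
$$\|e^\xi\mathcal A_\Sigma\|\le e^{C\,\mathrm{Area}(\Sigma)}$$
*for all $\Sigma$ in the family and all $\xi\in\mathfrak g\otimes\mathbb C$ with $|\xi|\le1$, acting on any set of boundary circles.*

*Proof.* Call a Weyl transformation bounded if $\sigma$ and its derivatives are uniformly bounded. By (A4), it changes an amplitude by a factor between $e^{\pm C\mathrm{Area}}$.

First let $\Sigma$ be closed. Take the Delaunay triangulation of a sufficiently fine net. It has at most $C\,\mathrm{Area}$ triangles, of uniformly bounded shape. After a bounded Weyl transformation and a bending of the edges, each vertex lies in a cap attached to a flat cylinder, which the edges cross along generating lines. Removing the caps gives a surface $\Sigma^\circ$ with
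$$|\mathcal A_\Sigma|\le e^{C\mathrm{Area}}\|\mathcal A_{\Sigma^\circ}\|.$$

By (A2) and (A3), $\|\mathcal A_{\Sigma^\circ}\|^2$ is the amplitude of $\Sigma^\circ$ glued to its mirror image. The edges double to disjoint circles, which cut this surface into pairs of pants, one for each triangle. The pants range over a precompact family, so their amplitudes are bounded. A contraction of tensors along a graph without loops is bounded by the product of their norms. This proves the closed case.

If $\Sigma$ has boundary, a bounded Weyl transformation makes $\Sigma\cup\bar\Sigma$ a closed surface of bounded geometry. Its amplitude is $\|\mathcal A_\Sigma\|^2$, so the claim follows for $\xi=0$.

Finally, uniformize a collar of fixed width of a boundary circle of length $\ell$. The harmonic measure of one side has no critical point in an annulus or a strip. By compactness, its gradient is uniformly bounded above and below in the middle of the collar. So after a bounded Weyl transformation the collar contains a flat cylinder, with amplitude $e^{-t(\mathsf D-c/12)}$ and $t\ge1/(C\ell)$. By (A6) we may move $e^\xi$ to this cylinder. The Sugawara construction gives $\|\xi\|\le C\sqrt\Delta$ on weight $\Delta$, so
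$$\|e^\xi e^{-t\mathsf D}\|\le e^{C/t}\le e^{C\ell}.$$
The remaining pieces have bounded geometry. ∎

## 2. Renormalization map

In this section we work in the double of a fixed theory $F$. We define a renormalization map for gases of local insertions and study its linear part.

### 2.1. Polymer gas

A *polymer* is a nonempty set $X$ of blocks of a torus that is connected under touching. It is *small* if $|X|\le12$ and *large* otherwise. Two polymers are *compatible* if none of their blocks touch.

Fix a local rule, invariant under the lattice symmetries, that produces a smooth region $N(X)$ between the $\frac14$- and $\frac13$-neighborhoods of $X$ in the maximum metric. An *activity* $K$ assigns to each polymer a state $K(X)\in\mathfrak h(\partial N(X))$. For $A>1$, set
$$\|K\|=\sup_XA^{|X|}\|K(X)\|,\qquad \Xi_{\mathbb T}(K)=\sum_{\{X_i\}\ \text{compatible}}\Big\langle\prod_iK(X_i)\Big\rangle_{\mathbb T}.$$
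The empty family contributes $Z_F(\mathbb T)^2$. The group $G$ acts isometrically on activities and preserves $\Xi_{\mathbb T}$.

Let $L\ge49$ be odd. To a polymer $X$ of $L\mathbb T$ we assign a polymer $\bar X$ of $\mathbb T$. If $X$ is large, $\bar X$ is the set of big blocks containing a block of $X$. If $X$ is small, choose one of its blocks with probability $1/|X|$, and let $\bar X$ be the big block containing it. In both cases $N(X)\subset L\,N(\bar X)$. Define
$$\mathcal R(K)(U)=\sum_{\{X_i\}\ \text{compatible}}\mathbb E\Big[1_{\{\bigcup\bar X_i=U\}}\Big]\prod_iK(X_i),$$
where the product is included in $L\,N(U)$ and rescaled. Let $\Lambda$ be the linear part of $\mathcal R$.

**Proposition 2.1.** *There is $C_L$ such that the following hold for $A\ge C_L$, uniformly in $\mathbb T$.*

1. *$\Xi_{L\mathbb T}(K)=\Xi_{\mathbb T}(\mathcal R K)$, and $\mathcal R$ commutes with $G$.*
2. *The map $(K,\xi)\mapsto e^\xi\mathcal R(K)$ is analytic for $\|K\|<1/A$ and $|\xi|<1$.*
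3. *If $K$ vanishes on small polymers, then $\|\Lambda K\|\le(C_L/A)\|K\|$.*

*Proof.* Decompose $\bigcup\bar X_i$ into components. Polymers assigned to different components lie in disjoint regions $L\,N(U)$, so they are automatically compatible. With (A3) and (A6), this gives (1).

Walk around a spanning tree of $X$ and cut the walk into pieces of $L$ blocks. Each piece meets at most four big blocks. Hence, for large $X$,
$$|\bar X|\le 4+8|X|/L\le|X|/2 .$$
It follows that $A^{-|X|}\le A\cdot A^{-2|\bar X|}$ for every $X$, and the factor $A$ can be omitted for large $X$.

For given $U$ there are at most $2^{4L^2|U|}$ families. By Proposition 1.1, each rescaled inclusion, followed by $e^\xi$, has norm at most $C_L^{|U|}$. After enlarging $C_L$, the part of degree $k$ in $K$ therefore has norm at most
$$(A\|K\|)^k\sup_U(C_L/A)^{|U|}.$$
This proves (2). For $k=1$ and large polymers the factor $A$ is absent, which proves (3). ∎

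### 2.2. Light and heavy activities

A *striped torus* has two *marked* rows of blocks, at distance at least $30$ in both directions. The blocks of one of the two remaining strips are labelled *in*, and those of the other *out*. We also allow tori that are entirely in or entirely out. If $\mathbb T$ has marked rows at heights $y_i$, then $L\mathbb T$ has them at heights $Ly_i$.

Let $\mathcal S$ be the Banach space of activities $S$, given simultaneously on all striped tori, with the following locality property. Every isometry $N(X)\to N(X')$ that respects blocks and their labels carries $S(X)$ to $S(X')$. Let $\mathcal B\subset\mathcal S$ be the subspace of activities that do not depend on the labels. An element $S\in\mathcal S$ has restrictions $S^{\rm out},S^{\rm in}\in\mathcal B$. The map $\mathcal R$ is local and symmetric, so it acts near $0$ on $\mathcal S$ and on $\mathcal B$.

Divide a striped torus into an outer and an inner region by the center lines of the marked rows. For $a,a'\in V_{M+1}$ and $b\in W_M$, let $\mathbf u(a,a',b)\in\mathcal S$ be supported on single blocks $B$, with value
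$$\int_{B\cap\,\rm out}a(z)\,d^2z+\int_{B\cap\,\rm in}a'(z)\,d^2z+\int_{B\cap\,\rm lines}b(z)\,dx .$$
On one of the two lines, $b$ is replaced by its mirror image. Since $L$ is odd,
$$\Lambda\mathbf u(a,a',b)=\mathbf u(L^{2-\mathsf D}a,\;L^{2-\mathsf D}a',\;L^{1-\mathsf D}b).\tag{2.1}$$
These activities form the *light space* $\mathcal E_M$. On it we use the Euclidean norm $|\cdot|$ given by $A$ times the norm of $(a,a',b)$. It is equivalent to $\|\cdot\|$ with a constant $C$. We put $\mathbf u(a)=\mathbf u(a,a,0)\in\mathcal B$.

**Proposition 2.2.** *For $M=1$ and $M=17$ there is a $G$-equivariant projection $P_M:\mathcal S\to\mathcal E_M$ that preserves $\mathcal B$ and has $\|P_M\|\le C$. Given $\varepsilon>0$, if $L$ and then $A$ are sufficiently large,*
$$\|\Lambda\|\le L^3/2,\qquad\|\Lambda(1-P_M)\|\le\varepsilon L^{1-M},\qquad C_L/A\le L^{-16}.$$

*Proof.* For a block $B$, put
$$k_B=\sum_{X\ni B,\ X\ \rm small}|X|^{-1}S(X),$$
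included in the disc of radius $20$ about the center of $B$. Then $\|k_B\|\le C\|S\|/A$. At distance more than $14$ from the marked rows, $k_B$ depends only on the label of $B$ and is invariant under the symmetries of the square.

For $\mathbf u(a)$, the state $k_B$ is $a$ plus terms of higher weight. So there are unique $a,a'$ such that these bulk states of $S-\mathbf u(a,a',0)$ have no component of weight at most $M+1$. For this difference, add the $k_B$ over the blocks of one column within distance $14$ of a marked row. Regard the sum as a state on the circle of radius $40$ about the marked block. It is even in $x$. By the same triangularity, there is a unique $b$ such that the column state of $S-\mathbf u(a,a',b)$ has no component of weight at most $M$. Set $P_MS=\mathbf u(a,a',b)$.

The small polymers contribute to $\Lambda S$ only on single blocks, where they give the sum of the $k_B$ over a big block. Include each state first in a concentric disc of radius $L/10$, then rescale. A state with all weights at least $\Delta$ gains a factor $C(400/L)^\Delta$. The remaining inclusion has bounded norm by Proposition 1.1.

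A big block contains at most $L^2$ bulk states and $L$ column states. If $P_MS=0$, their weights are at least $M+1+\nu$ and $M+\nu$ respectively, for some $\nu>0$ depending only on $F$. So they contribute at most $CL^{1-M-\nu}\|S\|$. For general $S$ they contribute at most $CL^2\|S\|$. The large polymers are controlled by Proposition 2.1 (3). ∎

We now fix $\varepsilon$ so small that $C\varepsilon\le1/100$ for the finitely many constants $C$ that multiply it below. We then fix $L$ and $A$, with $A$ also large enough for the next proof.

### 2.3. Central charge of an activity

**Proposition 2.3.** *For $m=100,200$ and $K\in\mathcal B$ near $0$, the limit*
$$\varphi_m(K)=\lim_{n\to\infty}n^{-1}\log\Xi_{\mathbb T_{m,n}}(K)$$
*exists and is analytic in $K$. The $G$-invariant function*
$$\mathbf c(K)=\frac{200}{\pi}\big(2\varphi_{100}(K)-\varphi_{200}(K)\big)$$
*satisfies $\mathbf c(0)=c$ and $d\mathbf c(0)\,\mathbf u(a)=0$ for all $a\in V_2$.*

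*Proof.* Divide out a factor $e^{\pi c/3m}$ for each row. Call a row free if it contains no block of the polymer family, and cut the torus along the center lines of the free rows. Two adjacent free rows give the operator $\tau=e^{-2\pi\mathsf D/m}$.

Let $T_r$ be the sum of the operators of all slabs with $r\ge1$ occupied rows between two free rows. Such a slab has at least $r$ occupied blocks, and flat collars at both ends. So by Proposition 1.1 the trace norm of $T_r$ is at most
$$\|K\|(C/A)^r\le 2^{-r}\|K\|.$$
Families with no free row contribute $O(2^{-n})$ in the same way.

Put $\mathsf M(\lambda)=\lambda\tau+\sum_r\lambda^{r+1}T_r$. Summing over cyclic arrangements of slabs gives
$$e^{-\pi cn/3m}\,\Xi_{\mathbb T_{m,n}}(K)=-n\,[\lambda^n]\log\det(1-\mathsf M(\lambda))+O(2^{-n}).$$
For $K=0$, the determinant has exactly one zero in some disc $|\lambda|\le r_0$ with $1<r_0<3/2$, namely the simple zero $\lambda=1$. For small $K$ it still has exactly one zero $\lambda(K)$ there, analytic in $K$. Hence
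$$\varphi_m(K)=\frac{\pi c}{3m}-\log\lambda(K).$$

The derivative at $0$ is the vacuum expectation value on the cylinder, summed over one row. By Lemma 1.1, it equals $m$ times the coefficient of $\mathbf 1$ in $a$ when applied to $\mathbf u(a)$. This cancels in $\mathbf c$. ∎

## 3. Networks

In this section we cut the double of a torus into tiles. We then expand a network of perturbed tiles as a polymer gas, and choose counterterms that make the tubes irrelevant.

### 3.1. Tiles

The *fine mesh* on a torus has the blocks as cells. For a striped torus $\mathbb T$, the *striped mesh* on $L\mathbb T$ is defined as follows. The inner big blocks are subdivided into unit cells, and every other big block is one cell. A marked big block is a *transition cell*; it has $L-1$ extra vertices on its inner side.

Let $0<\rho<1/(100L)$. Put $\rho_p=\rho$ if the vertex $p$ belongs to a unit cell, and $\rho_p=L\rho$ otherwise. Remove the disc of radius $\rho_p$ about $p$ from both sheets of the double, and glue the two boundary circles. Within radius $10\rho_p$, make the metric cylindrical at the seam by a fixed rotationally symmetric Weyl factor, scaled by $\rho_p$.

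By (A4) and (A5), the resulting tube defines a state
$$\lambda_p(\mathbf 1+w_p),\qquad\lambda_p>0,$$
on the circles of radius $1/10$ about $p$, where $w_p$ has no vacuum component. The largest norm $\omega$ of the $w_p$ tends to $0$ with $\rho$.

Each edge doubles to a circle, and each cell to a sphere with holes. The *tile* of a cell is the amplitude of this sphere, multiplied by $\prod_p\lambda_p^{-\theta_p/2\pi}$, where $\theta_p$ is the angle of the cell at $p$. We also insert $\mathbf 1+v$ at the center of each ordinary cell and $\mathbf 1+b$ at the center of each transition cell. Here $v\in V_{18}$ and $b\in W_{17}$, in the coordinate in which the cell has side $1$.

A dilation by $L$ multiplies both $\lambda_p$ and the amplitude of a four-holed sphere by $L^{-c/3}$. So unit cells and outer cells have the same tile $\mathsf B(v)$. We denote the transition tile by $\mathsf T(b)$, and use its mirror image on the second marked row.

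Since $c>0$, every spin eigenspace of $H$ is infinite dimensional. So $H$, with its rotations and its antiunitary reflection, is isomorphic to a standard space independent of $F$. Fix such an isomorphism. Then $\mathsf B(v)$ and $\mathsf T(b)$ lie in real separable Hilbert spaces of tensors invariant under the isometries of the tile. These spaces depend only on $L$ and $\rho$. Tensors in them can be contracted along the edges of a mesh, and we call the resulting number a *network*.

Let $\iota(v)$ be the activity with value $v$ inserted at the center of each single block. Let $\iota'(b)$ be the similar activity on marked blocks.

**Proposition 3.1.** *Let $\rho,v,b$ be small, and let $\mathsf U,\mathsf U_o,\mathsf U_t,\mathsf U_i$ be invariant tensors of norm at most $1/C_\rho$. There are activities $K_0(v,\mathsf U)\in\mathcal B$ and $S_1(v,b,\mathsf U_o,\mathsf U_t,\mathsf U_i)\in\mathcal S$, analytic in their arguments, with the following properties.*

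1. *$\Xi_{\mathbb T}(K_0)$ is the fine network on $\mathbb T$ with tile $\mathsf B(v)+\mathsf U$.*
2. *$\Xi_{\mathbb T}(S_1)$ is the striped network on $L\mathbb T$ with outer, transition and inner tiles $\mathsf B(v)+\mathsf U_o$, $\mathsf T(b)+\mathsf U_t$ and $\mathsf B(v)+\mathsf U_i$.*
3. *$S_1^{\rm out}=K_0(v,\mathsf U_o)$ and $S_1^{\rm in}=\mathcal RK_0(v,\mathsf U_i)$. Moreover $K_0(\gamma v,\gamma\mathsf U)=\gamma K_0(v,\mathsf U)$ for $\gamma\in G$.*
4. *If $u$ bounds the norms of the perturbing tensors, then*
$$K_0=\iota(v)+O(\omega+|v|^2+C_\rho u),\qquad S_1=\iota'(b)+O(\omega+|v|+|b|^2+C_\rho u).$$

*Proof.* Expand the network in the perturbing tensors, and call the cells that carry one *modified*. Sew the other tiles together by (A3). Expand their insertions $\mathbf 1+v$ and $\mathbf 1+b$. At each vertex not on a modified cell, expand $\mathbf 1+w_p$.

Each term is described by a set of *objects*: modified cells, insertions of $v$ or $b$, and insertions of $w_p$. An object occupies the blocks of its cell, or of the cells around $p$. The components of the occupied set are compatible polymers. Two objects that exclude each other occupy a common cell, so the sum factorizes over components. This defines an activity.

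Let $Y$ be the union of the modified cells in a polymer $X$, and let $l$ be their number. The perturbing tensors and the tubes at the vertices of $Y$ define a state on the boundary of a smoothed $\frac18$-neighborhood of $Y$. By Proposition 1.1, its norm is at most $(C_\rho u)^l$. The other objects are states on discs of radius $1/10$ disjoint from this neighborhood. The inclusion in $N(X)$ has norm at most $C_L^{|X|}$, independently of $\rho$.

A polymer with $k$ objects has at most $4L^2k$ blocks. Its total contribution to the norm of the activity is therefore at most the $k$-th power of $O(\omega+|v|+|b|+C_\rho u)$. This proves convergence and analyticity.

For the fine mesh we call this activity $K_0$. For the striped mesh, we let $S_1$ be its image under $\mathcal R$. In the outer region the polymers are unions of big blocks, and $\mathcal R$ only includes and rescales them. This gives (3), where equivariance follows from (A6). The terms with one object give (4). ∎

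### 3.2. Tuning

**Proposition 3.2.** *Given $\delta>0$, for all sufficiently small $\rho$ there are a $G$-invariant $v$ and a vector $b$, both of size $O(\delta)$, such that*
$$\|\mathcal R^jK_0(v,0)\|\le\delta L^{-16j}\quad(j\ge0),\qquad\|\mathcal R^{j-1}S_1(v,b,0,0,0)\|\le\delta L^{-16j}\quad(j\ge1).$$

*Proof.* Put $P=P_{17}$ and $\vartheta=L^{-16}/4$. By (2.1), $\vartheta^{-1}\Lambda$ is symmetric on the light space, with eigenvalues at least $4$. The map $v\mapsto P\iota(v)$ is triangular in the weight, hence invertible with bounds $C$.

Let $r>0$ be small, and take $\rho$ so small that $\omega\ll r$. On the ball of $G$-invariant $v$ with $|P\iota(v)|\le2r$, put
$$K_j=\mathcal R^jK_0(v,0),\qquad f_j=PK_j/(r\vartheta^j).$$
By Proposition 3.1 (4), $|f_0|>1$ on the boundary, $f_0$ has nonzero degree, and $\|(1-P)K_0\|\le Cr$.

Suppose that $|f_i|\le1$ for $i\le j$. We have $K_{i+1}=\Lambda K_i+O(\|K_i\|^2)$ and $\|\Lambda(1-P)\|\le4\varepsilon\vartheta$. By induction,
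$$\|(1-P)K_{j+1}\|\le Cr\vartheta^{j+1},\qquad|f_{j+1}-\vartheta^{-1}\Lambda f_j|\le C\varepsilon+O(r)\le1.$$
Lemma 7.1 gives $v$ with $\|K_j\|\le Cr\vartheta^j$ for all $j$.

Now apply the same argument to $S_j=\mathcal R^{j-1}S_1$, with a radius $r'\gg r$. The variable is $b$, and $f_j$ is the line coordinate of $PS_j$ divided by $r'\vartheta^{j-1}$. The two bulk coordinates are those of $K_{j-1}$ and $K_j$. They are already $O(r\vartheta^{j-1})$, and by (2.1) they do not enter the line coordinate at linear order. We obtain $\|S_j\|\le Cr'\vartheta^{j-1}$. Taking $r'$ small finishes the proof. ∎

### 3.3. Symmetry lines

Write $\mathsf B=\mathsf B(v)$ and $\mathsf T=\mathsf T(b)$ for the tuned tiles. We let $G$ act on a bulk tensor through all four legs, and on a transition tensor through its $L$ inner legs. For $S\in\mathcal S$, let $\eta(S)\in W^{\rm cur}$ be the current part of the line coordinate of $P_1S$, and put
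$$h(S)=\|(1-P_1)S\|.$$

**Lemma 3.1.** *There is a linear isomorphism $\xi\mapsto J_\xi$ from $\mathfrak g$ to $W^{\rm cur}$ with the following property. Let $\mathbf e(\xi)\in\mathcal S$ be supported on single marked blocks, with value the integral of $J_\xi$ along the inner side. Then*
$$\frac d{dt}\Big|_{t=0}S_1(v,b,0,e^{t\xi}\mathsf T-\mathsf T,0)=\mathbf e(\xi)+o(1)|\xi|,$$
*where $o(1)\to0$ as $\delta,\rho\to0$. Moreover $\eta(\mathbf e(\xi))=J_\xi$ and $\|\mathbf e(\xi)\|\le C|J_\xi|$.*

*Proof.* The tensor $e^\xi\mathsf T$ is analytic in $\xi$ by Proposition 1.1. By (A6), $\xi\mathsf T$ is the tile with the current integrated along the doubled inner edges. On the two flat sheets this is the integral of a real current $J_\xi\in\mathbb F$, even in $x$. It is nonzero for $\xi\ne0$, so $\xi\mapsto J_\xi$ is an isomorphism by Lemma 1.1.

Consider the state of one such modified cell together with its tubes. Suppose the current is inserted within distance $1/20$ of a vertex on one sheet. In the cylinder coordinate of the tube, its distance from the end on the other sheet is at least $\log(1/10\rho)$. Replacing the propagation over this distance by the vacuum projection costs $O(\rho^{\Delta_1})$, and removes the tube. The path of integration has length $O(\log(1/\rho))$ in this coordinate. Tubes away from the current are removed at a cost tending to $0$ as well.

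So this state is the integral of $J_\xi$ along the inner side, up to $o(1)|\xi|$. In particular it is bounded uniformly in $\rho$. Every other polymer in the derivative contains this state and at least one small object. The estimate in the proof of Proposition 3.1 now gives the formula. The last two assertions follow from the definition of $P_1$. ∎

## 4. Comparison of two scales

In this section we show that a theory near $F$ defines a fixed point of the renormalization map of $F$, up to symmetry.

Put $\mathbb T_*=\mathbb T_{100,200}$. For $\alpha,\beta\in\{0,1\}$, let $\mathbb T^{\alpha\beta}$ be this torus with marked rows at $y=-30-\alpha$ and $y=30+\beta$, the row $y=0$ being inner.

For every theory we choose $L$, $A$, $\delta$, a radius $\rho$ with $1/\rho\in\mathbb Z$, and tuned tiles. We take $\delta$ and $\rho$ small enough for the conditions below, all of which involve only that theory. The first condition, available by Proposition 3.2, is the following. The logarithms of the tuned striped networks on $L^j\mathbb T^{\alpha\beta}$ $(j\ge1)$, and of the tuned fine network on $L^j\mathbb T_*$ $(j\geq0)$, are within $L^{-16j}$ of $2\log Z_F(\mathbb T_*)$.

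Let $F$ and $F'$ have the same $L$ and $\rho$, and tuned tiles $(\mathsf B,\mathsf T)$ and $(\mathsf B',\mathsf T')$ close to each other. We expand the networks of $F'$ in terms of $F$. For small $\xi$ in the Lie algebra $\mathfrak g$ of $F$, put $\gamma=e^\xi$ and
$$K_j=\mathcal R^jK_0(v,\mathsf B'-\mathsf B),\qquad S_j=\mathcal R^{j-1}S_1(v,b,\ \mathsf B'-\mathsf B,\ \gamma\mathsf T'-\mathsf T,\ \gamma\mathsf B'-\mathsf B),$$
as long as these stay in the domain of $\mathcal R$. Since $v$ and $\mathsf B$ are $G$-invariant, $E_j=S_j-K_{j-1}$ satisfies
$$E_j^{\rm out}=0,\qquad E_j^{\rm in}=\gamma K_j-K_{j-1},\tag{4.1}$$
$$E_{j+1}=\Lambda E_j+O\big((\|K_{j-1}\|+\|E_j\|)\,\|E_j\|\big).\tag{4.2}$$

The operator $\gamma$ has been applied on both sides of every inner edge, so it does not change the network. The first condition on $F'$ therefore gives, for all $k\ge0$,
$$\big|\log\Xi_{L^k\mathbb T^{\alpha\beta}}(S_j)-\log\Xi_{L^k\mathbb T_*}(K_{j-1})\big|\le 2L^{16}L^{-16j}.\tag{4.3}$$
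We abbreviate $\eta_j=\eta(E_j)$ and $h_j=h(E_j)$.

### 4.1. Detection of an interface

For $a\in V_2$ and $b\in W^{\rm sc}$, consider the insertion on $\mathbb T_*$
$$\mathcal D(a,b)=\int_{30<y<31}a\,d^2z+\int_{y=31}b\,dx-\int_{y=30}b\,dx .$$
It is the change in $\mathbf u(0,a,b)$ when $\beta$ goes from $0$ to $1$. Let $Q(a,b)$ be the connected correlation function of $\mathcal D(a,b)$ with its mirror image under $y\mapsto-y$.

**Lemma 4.1.** *The quadratic form $Q$ is nonnegative. It vanishes exactly when $a$ and $b$ are multiples of $\mathbf 1$.*

*Proof.* Let $\Psi_{\mathcal D}$ and $\Psi$ be the amplitudes of the half torus $0\le y\le100$ with and without the insertion. Then
$$Q=\frac{\|\Psi_{\mathcal D}\|^2}{\|\Psi\|^2}-\frac{\langle\Psi_{\mathcal D},\Psi\rangle^2}{\|\Psi\|^4}\ge0,$$
with equality only if $\Psi_{\mathcal D}$ is proportional to $\Psi$. In that case, pairing with the vacuum at $y=100$ gives a multiple of the vacuum at $y=0$.

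The components $a_\Delta,b_\Delta$ of weight $\Delta>0$ are primary scalars. Put $\epsilon_n=2\pi(\Delta+2n)/100$. Their contribution to the state at $y=0$ is a sum over $n\ge0$ of positive multiples of
$$(e^{-30\epsilon_n}-e^{-31\epsilon_n})\,\big(L(-1)\bar L(-1)\big)^n\big(a_\Delta/\epsilon_n-b_\Delta\big).$$
These vectors are orthogonal for different $(\Delta,n)$, and $(L(-1)\bar L(-1))^n$ is injective on primary scalars of positive weight. Taking $n=0,1$ gives $a_\Delta=b_\Delta=0$. The converse is clear. ∎

**Lemma 4.2.** *Given $C_1$, there are $\delta_1>0$ and $C_2$, depending only on $C_1,F,L,A$, with the following property. Let $\sigma_j\le1$ satisfy $\sigma_j\ge L^{-7j}$ and $\sigma_j\ge L^{-7}\sigma_{j-1}$. Suppose that for $1\le j\le J$,*
$$\|K_{j-1}\|+\|E_j\|\le\delta_1,\qquad|\eta_j|+h_j\le C_1\sigma_j .$$
*Then $\|E_j\|\le C_2\sigma_j$ for $1\le j\le J$.*

*Proof.* We use induction on $j$. Fix an integer $k$, to be chosen below. For $i\le j$, let $S_i^{\alpha\beta}$ be the activity $S_i$ on $L^{k+j-i}\mathbb T^{\alpha\beta}$. These are four activities on the same torus. Write
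$$\square f=f^{11}-f^{10}-f^{01}+f^{00},\qquad\mu_i=\square S_i .$$

By locality, $\mu_i(X)$ vanishes unless $N(X)$ meets both bands swept out by the marked rows. Such polymers are large, and $\Lambda$ preserves this support property. The first differences of $S_i^{\alpha\beta}$ have norm at most $2\|E_i\|$. So Proposition 2.1 and Taylor's formula give, for small $\delta_1$,
$$\|\mu_{i+1}\|\le L^{-15}\|\mu_i\|+O(\|E_i\|^2).$$
We have $\|\mu_1\|\le1$. For $i<j$, the induction hypothesis gives $\|E_i\|\le C_2L^{7(j-i)}\sigma_j$. Hence
$$\|\mu_j\|\le O\big((1+C_2^2)\sigma_j^2\big),\tag{4.4}$$
with a constant independent of $k$.

Write $P_1E_j=\mathbf u(0,a,b+\eta_j)$ with $b\in W^{\rm sc}$. Split $(a,b)=\zeta^{\mathbf 1}+\zeta$ into multiples of $\mathbf 1$ and the rest. Put $\psi=\log\Xi_{L^k\mathbb T_*}$. Taylor's formula gives
$$\square\psi(S_j)=d\psi(0)\mu_j+d^2\psi(0)\big(S_j^{10}-S_j^{00},\,S_j^{01}-S_j^{00}\big)+O_k\big(\delta_1\|\mu_j\|+\delta_1\|E_j\|^2\big).$$

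The left side is $O(\sigma_j^2)$ by (4.3). Since $d\psi(0)=d\log\Xi_{\mathbb T_*}(0)\,\Lambda^k$, the first term on the right is $O(L^{-16k})\|\mu_j\|$. The second term equals
$$Q\big(L^{k(2-\mathsf D)}a,\ L^{k(1-\mathsf D)}b\big)+O_k\big((|\eta_j|+h_j)\|E_j\|\big).$$
Indeed, the light parts of the two differences are mirror images supported far apart, so the compatibility condition plays no role. The two scaling operators have eigenvalues at least $1$. By Lemma 4.1, this value of $Q$ is at least $q|\zeta|^2$, with $q>0$ independent of $k$. Thus
$$q|\zeta|^2\le O_k\big(\sigma_j^2+C_1\sigma_j\|E_j\|+\delta_1\|E_j\|^2\big)+\big(O(L^{-16k})+O_k(\delta_1)\big)\|\mu_j\|.\tag{4.5}$$

Next use (4.3) with $k=0$ and $\alpha=0$, expanded to first order. The identity components contribute $100(60+\beta)a_{\mathbf 1}+200\,b_{\mathbf 1}$. The two values of $\beta$ give
$$|\zeta^{\mathbf 1}|=O\big(|\zeta|+|\eta_j|+h_j+\sigma_j^2+\delta_1\|E_j\|\big).\tag{4.6}$$

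Finally, $\|E_j\|\le C(|\zeta|+|\zeta^{\mathbf 1}|+|\eta_j|+h_j)$. Combine this with (4.4)–(4.6). Choosing first $k$ large and then $\delta_1$ small, we obtain
$$\tfrac12\|E_j\|^2\le O_{k,C_1}(\sigma_j^2)+\tfrac18C_2^2\sigma_j^2 .$$
For $C_2$ large this completes the induction. ∎

### 4.2. Convergence to a fixed point

**Proposition 4.1.** *If $(\mathsf B',\mathsf T')$ is sufficiently close to $(\mathsf B,\mathsf T)$, there is $\gamma=e^\xi$ such that $\|K_j\|\le5\delta$ for all $j$, and*
$$K_*=\lim_{j\to\infty}\gamma^jK_j$$
*exists and satisfies $\gamma\mathcal R(K_*)=K_*$. The element $\xi$ can be confined to any prescribed neighborhood of $0$.*

*Proof.* Normalize the norm of $\mathfrak g$ by $|\xi|=|J_\xi|$. Let $j_1$ be large, and put $\tau=L^{-7j_1}$. We consider $|\xi|\le3\tau$, and set
$$\sigma_j=L^{-7j}\quad(j\le j_1),\qquad\sigma_j=4^{j_1-j}\tau\quad(j\ge j_1).$$

*The first $j_1$ steps.* Suppose first that $F'=F$, and put $Y_j=S_j(\xi)-S_j(0)$. By Lemma 3.1, $Y_1=\mathbf e(\xi)+o(1)|\xi|+O(C_\rho|\xi|^2)$. For $j\le j_1$, Proposition 3.2 and the bound $\|\Lambda\|\le L^3/2$ give
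$$\|Y_j\|\le CL^{3j}|\xi|,\qquad Y_{j+1}=\Lambda Y_j+O(\delta L^{-13j}+L^{6j}\tau)|\xi|.$$
The error terms have sum $O(\delta+L^{-j_1})|\xi|$.

The map $\Lambda$ is the identity on the current part of $\mathcal E_1$, and $\|\Lambda(1-P_1)\|\le\varepsilon$. Therefore, for $\delta,\rho$ small and $j_1$ large,
$$|\eta(Y_j)-J_\xi|\le|\xi|/4,\qquad h(Y_j)\le C|\xi|,\qquad h(Y_{j_1})\le|\xi|/10 .$$
Also $E_j=Y_j+O(\delta L^{-16j})$. So there is a constant $C_1\geq2$, independent of $\delta$ and $\rho$, such that
$$\|K_{j-1}\|+\|E_j\|<4\delta,\qquad|\eta_j|+h_j<C_1\sigma_j\qquad(j\le j_1),\tag{4.7}$$
$$|\eta_{j_1}-J_\xi|<\tau,\qquad h_{j_1}<\tau.\tag{4.8}$$
Fix $j_1$. By continuity, these inequalities persist, uniformly in $\xi$, for all tiles $(\mathsf B',\mathsf T')$ in a neighborhood of $(\mathsf B,\mathsf T)$.

*The remaining steps.* We require $5\delta\le\delta_1$, where $\delta_1$ and $C_2$ are given by Lemma 4.2. Put $f_j=\eta_j/\sigma_j$ for $j\ge j_1$. By (4.8), $|f_{j_1}|>1$ on the sphere $|\xi|=3\tau$, and $f_{j_1}$ has nonzero degree.

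Suppose $|f_i|\le1$ for $j_1\le i\le j$. We claim that, in the same range,
$$h_i\le\sigma_i,\qquad\|K_{i-1}\|+\|E_i\|\le5\delta,\qquad\|E_i\|\le C_2\sigma_i .$$
At each step, the third inequality follows from the first two, (4.7) and Lemma 4.2. Then (4.2) gives
$$h_{i+1}+|\eta_{i+1}-\eta_i|\le\big(C\varepsilon+O(\delta C_2)\big)\sigma_i\le\sigma_{i+1},$$
provided $\delta$ is small. By (4.1) and (4.2),
$$\|K_i\|\le\|K_{i-1}\|+C_2\sigma_i,\qquad\|E_{i+1}\|\le L^3C_2\sigma_i .$$
Since $\sum_{i\ge j_1}\sigma_i\le2\tau$, the second inequality also propagates if $j_1$ was taken large enough. This proves the claim, and shows that $|f_{j+1}-4f_j|\le1$.

Lemma 7.1 now gives $\xi$ with $|f_j|\le1$ for all $j\geq j_1$. For this $\xi$, (4.1) gives
$$\|\gamma^jK_j-\gamma^{j-1}K_{j-1}\|\le C_2\sigma_j,$$
so the limit exists. Finally $\gamma^{j+1}K_{j+1}=\gamma\mathcal R(\gamma^jK_j)$, which gives the fixed point equation. ∎

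## 5. Countability

In this section we identify the central charge of $F'$ with a critical value, and prove the main theorems.

### 5.1. The space of fixed points

Consider the set
$$\mathcal M=\{(K,\xi)\in\mathcal B\times\mathfrak g\ \text{near }(0,0)\ :\ e^\xi\mathcal R(K)=K\}.$$
The equation is analytic by Proposition 2.1. Its derivative in $K$ at the origin is $\Lambda-1$. By (2.1) and Proposition 2.2, this operator is Fredholm of index $0$, and its kernel is given by the vectors of weight $2$ in $V_2$. By the Lyapunov–Schmidt reduction, $\mathcal M$ is an analytic subset of a finite dimensional real analytic manifold. We take $\delta$ so small that $(K_*,\xi)\in\mathcal M$, and that Proposition 2.3 applies to all $K_j$.

**Proposition 5.1.** *Let $F'$ be as in Proposition 4.1, with central charge $c'$. Then*
$$\mathbf c(K_*)=c',\qquad\Xi_{\mathbb T}(K_*)=Z_{F'}(\mathbb T)^2\quad\text{for every }\mathbb T .$$
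*Moreover, $d\mathbf c(K_*)$ vanishes on the tangent space at $(K_*,\xi)$ of every submanifold of $\mathcal M$ through this point.*

*Proof.* Primes denote the objects of Sections 2 and 3 formed with $F'$. Let $K'_j$ be the tuned orbit of $F'$, so that $\|K_j'\|\le L^{-16j}$. The activities $K_j$ and $K_j'$ represent the same fine networks on the tori $L^j\mathbb T$. Hence
$$\Xi_{\mathbb T}(K_j)=\Xi'_{\mathbb T}(K'_j),\qquad\mathbf c(K_j)=\mathbf c'(K'_j).\tag{5.1}$$
Both left sides are $G$-invariant. Letting $j\to\infty$ proves the first two assertions.

Let $a\in V_2$, and add the tensor $t(\mathsf B(v+a)-\mathsf B(v))$ to the tile $\mathsf B'$. In the expansion in terms of $F$, this replaces $v$ by $v+ta$. In the expansion in terms of $F'$, it is a perturbing tensor. For each $j$, (5.1) remains true for small $t$. Let $\dot K_j$ and $\dot K'_j$ be the derivatives at $t=0$.

We have $\|\dot K'_j\|=O(L^{3j}|a|)$, and the nonlinear part of the recursion for $\dot K_j'$ is $O(L^{-13j}|a|)$. By Proposition 2.2 for $F'$, it follows that $h'(\dot K'_j)=O(10^{-j}|a|)$. Since $d\mathbf c'(0)$ vanishes on the light space,
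$$d\mathbf c(K_j)\dot K_j=d\mathbf c'(K'_j)\dot K'_j=O(10^{-j}|a|).\tag{5.2}$$
The constants here may depend on $F'$ and $\rho$.

Put $\Theta_j=\gamma\,d\mathcal R(\gamma^jK_j)$, which converges to $\Theta=\gamma\,d\mathcal R(K_*)$. Decompose $\mathcal B=\mathbf u(V_2)\oplus\ker P_1$. The first diagonal block of each $\Theta_j$ has an inverse of norm at most $1+O(\delta)$. The other three blocks have norm at most $C\varepsilon+O(\delta)$.

Consequently $\Theta_j$ acts as a uniform contraction on the graphs of linear maps $\mathbf u(V_2)\to\ker P_1$ of norm at most $C$. On such a graph it reduces the norm of the first component by at most a factor $2$. By Proposition 3.1, $\dot K_0$ is close to $\iota(a)$, so these vectors form such a graph. Hence the spaces
$$\mathcal Y_j=\{\gamma^j\dot K_j:a\in V_2\}$$
are graphs converging to a $\Theta$-invariant graph $\mathcal Y$, and $\|\dot K_j\|\ge 2^{-j}|a|/O(1)$. By (5.2), $d\mathbf c(K_*)$ vanishes on $\mathcal Y$. The same block estimates show that $\Theta$ has spectral radius less than $1/2$ on $\mathcal B/\mathcal Y$.

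It remains to show that the first component $\dot K$ of a tangent vector to $\mathcal M$ lies in $\mathcal Y$. Differentiating the fixed point equation gives
$$(\Theta-1)\dot K\in\mathfrak gK_* .$$
By equivariance, $\Theta(\xi'K_*)=(\mathrm{Ad}_\gamma\xi')K_*$ for $\xi'\in\mathfrak g$. So $\mathbb R\dot K+\mathfrak gK_*$ is a finite dimensional $\Theta$-invariant space, on which all eigenvalues have modulus $1$. Its image in $\mathcal B/\mathcal Y$ must be zero. ∎

### 5.2. Main theorems

**Theorem 5.1.** *The set of central charges of compact conformal field theories is countable.*

*Proof.* There are countably many pairs $(L,\rho)$. For each pair, the tuned tiles of the corresponding theories form a subset of a separable Hilbert space.

Let $F$ be one of these theories. By Propositions 4.1 and 5.1 and Lemma 7.2, all theories whose tiles lie in some neighborhood of those of $F$ have central charge in a countable set. By the Lindelöf property, countably many such neighborhoods cover the subset. ∎

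**Corollary 5.1.** *If a family of compact conformal field theories is parametrized by a connected topological space and its central charge is continuous, then the central charge is constant.*

**Theorem 5.2.** *There are countably many finite dimensional real analytic manifolds $M_i$, and analytic functions $Z_{i,\beta}$ on them for $\beta\in\mathbb Q_{>0}$, with the following property. For every compact conformal field theory there are $i$ and $p\in M_i$ such that*
$$\big(\mathrm{Tr}\,e^{-2\pi\beta(\mathsf D-c/12)}\big)^2=Z_{i,\beta}(p)\qquad\text{for all }\beta\in\mathbb Q_{>0}.$$
*Among the theories for which $F\otimes\bar F$ has no scalar of weight $2$, only countably many spectra of $\mathsf D$ occur.*

*Proof.* Use the countable covering in the previous proof. Take for the $M_i$ the manifolds containing the sets $\mathcal M$, and for $Z_{i,\beta}$ the polynomial $\Xi_{\mathbb T_{m,n}}(K)$ with $n/m=\beta$. The first assertion follows from Proposition 5.1.

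If $F\otimes\bar F$ has no scalar of weight $2$, then $\Lambda-1$ is invertible, so $K=0$ on $\mathcal M$. All nearby theories then have the partition function of $F$. Apply the Lindelöf property to the set of theories of this kind. ∎

## 6. Example

In this section we show that countability holds neither for the theories themselves nor for solutions of the bootstrap equation on the sphere.

The full vertex operator algebras that [Mo1, Section 5] attaches to the even unimodular lattice of signature $(N,N)$ are the toroidal compactifications, which are standard examples of Segal's axioms. They form a family of dimension $N^2$ with uncountably many different spectra, all with $c=N$. So the manifolds in Theorem 5.2 cannot be replaced by points.

For $c\ge1$, let $\mathrm{Vir}_c$ be the unitary Virasoro vertex operator algebra. By [Mo1, Section 2.3], $\mathrm{Vir}_c\otimes\overline{\mathrm{Vir}}_c$ is a full vertex algebra. It is unitary and has discrete spectrum, and all its correlation functions on the sphere are consistent. Theorem 5.1 gives:

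**Corollary 6.1.** *For all but countably many $c\ge1$, the full vertex operator algebra $\mathrm{Vir}_c\otimes\overline{\mathrm{Vir}}_c$ is not contained in any compact conformal field theory with the same energy-momentum tensor.*

## 7. Appendix

The first lemma is a discrete form of Ważewski's principle.

**Lemma 7.1.** *Let $U_{-1}$ be an open ball in $\mathbb R^d$, and let $f_0:\overline U_{-1}\to\mathbb R^d$ be continuous, with $|f_0|>1$ on the boundary and nonzero degree over $0$. Let $\Gamma$ be a symmetric matrix with eigenvalues at least $3$. Put $U_j=\{p\in U_{j-1}:|f_j(p)|<1\}$. Suppose that for each $j\geq0$, $f_{j+1}$ is continuous on $\overline U_j$ and $|f_{j+1}-\Gamma f_j|\le1$ there. Then there is $p$ with $|f_j(p)|\le1$ for all $j$.*

*Proof.* The case $d=0$ is trivial. Suppose $|f_j|>1$ on $\partial U_{j-1}$ and $\deg(f_j,U_{j-1},0)\ne0$. Then $|f_j|=1$ on $\partial U_j$, and $\deg(f_j,U_j,0)\neq0$ by excision. On $\partial U_j$ we have $\langle f_{j+1},f_j\rangle\ge2$. So $|f_{j+1}|>1$ there, and the linear homotopy from $f_j$ to $f_{j+1}$ has no zero on $\partial U_j$. Hence $\deg(f_{j+1},U_j,0)\ne0$. By induction the nested compact sets $\overline U_j$ are nonempty. ∎

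The second lemma is the analytic form of Sard's theorem. We use the fact that an analytic subset of a second countable, finite dimensional real analytic manifold is a countable union of connected analytic submanifolds [BM].

**Lemma 7.2.** *Let $\mathcal M$ be such an analytic subset, and $f$ an analytic function on the ambient manifold. Consider the points $p\in\mathcal M$ at which $df$ vanishes on the tangent space of every submanifold of $\mathcal M$ through $p$. Then $f$ takes only countably many values at these points.*

*Proof.* Write $\mathcal M$ as a countable union of analytic submanifolds. Each of the points in question is a critical point of the restriction of $f$ to one of them. The critical set of such a restriction is analytic, so it is again a countable union of connected submanifolds. On each of these $f$ is constant. ∎
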